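\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dx}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{How Small Is the Identified Set? Estimation in Nonidentified Panel Probit Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The coefficients of probit models with fixed effects are generally not point identified, yet their computed identified sets are tiny. We determine the order of these sets in the dynamic model of state dependence and in the static model with a binary treatment. With $T$ periods, the logarithm of the worst-case diameter is of order $-T^2$ for unrestricted effects and $-T^2\log T$ for bounded effects. For bounded effects, we also characterize the minimax error for every number of units $n$. A Tikhonov-regularized moment condition yields an efficient, correctly centered estimator once $T$ exceeds a multiple of $\sqrt{\log n/\log\log n}$. Below a smaller multiple of this quantity, no estimator is uniformly root-$n$ consistent.
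\end{abstract}

\noindent{\footnotesize\textbf{Keywords}: incidental parameters, state dependence, partial identification, functional differencing, Tikhonov regularization, minimax risk.}

\section{Introduction}
Nonlinear panel models with fixed effects give rise to a linear inverse problem. Let $\theta$ be the common parameter and $\alpha$ the effect of one unit. A function $\psi$ of that unit's outcomes delivers a moment condition free of $\alpha$ if it solves
\begin{equation*}
K\psi=0,\qquad (K\psi)(\alpha)=\E_{\theta,\alpha}\psi.
\end{equation*}
This is the functional differencing approach of Bonhomme (2012) to the incidental parameter problem of Neyman and Scott (1948). It succeeds in the logit model. In the probit model, whose dynamic version goes back to Heckman (1981), point identification can fail; see Chamberlain (2010).

The failure appears to be very mild. Honor\'e and Tamer (2006) computed identified sets for dynamic probit models and found them to be remarkably small. Similar findings for static models appear in Chernozhukov, Fern\'andez-Val, Hahn, and Newey (2013) and Botosaru, Loh, and Muris (2024). Dhaene and Weidner (2023) observed numerically that the probit operator has no zero eigenvalue, but has eigenvalues very close to zero. These computations raise two questions. How fast does the identified set shrink with the number of periods $T$? How large must $T$ be, relative to the number of units $n$, before nonidentification stops affecting inference? To our knowledge, the order of neither quantity was known for these models. We determine both for the two basic designs, in which the regressor is the lagged outcome or a binary treatment.

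Our starting point is an idea of Babii and Florens (2017): Tikhonov regularization can be analyzed without any injectivity condition, because the filter $\lambda(\lambda I+K^*K)^{-1}$ preserves the null space of $K$ and damps its orthogonal complement. They use this to describe what an estimator recovers when completeness fails. We use the part that the filter preserves. The probit operator has no informative null vector, but we show that the efficient score is close to a function $\psi$ with $|K\psi|\le\exp(-cT^2\log T)$. The filter finds such a function by solving one linear system.

\paragraph{Contribution and related literature.}
First, we contribute to the study of partial identification in panels. Chernozhukov et al.\ (2013) obtain rates, up to exponential in $T$, at which bounds on average effects shrink. We obtain upper and lower bounds for the coefficient itself. They match up to the constant in the exponent, and the rate is faster than exponential.

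Second, we contribute to large-$T$ bias correction; see Hahn and Newey (2004), Carro (2007), Fern\'andez-Val (2009), and Dhaene and Jochmans (2015). Corrections of a fixed order require $T$ to grow like a power of $n$. This includes the order-$k$ orthogonalization of Bonhomme, Jochmans, and Weidner (2026), which needs $n=o(T^k)$. The closest work is Dhaene and Weidner (2023), who apply spectral filters to a score, conjecture a bias of order $T^{-k-1}$ after $k$ iterations, and leave the trade-off with variance open. Tikhonov-regularized scores also appear in Bonhomme and Weidner (2022). Beyhum, Dhaene, Pakel, and Weidner (2026) obtain exponentially small bias for average effects. A bias of order $e^{-cT}$ calls for $T$ of order $\log n$. We show that order $\sqrt{\log n/\log\log n}$ is both necessary and sufficient, with no loss of efficiency.

Third, our proofs connect these questions to polynomial inequalities on transcendental curves. Coman and Poletsky (2003, 2007) found the order $\exp(T^2\log T)$ for the exponential curve and for graphs of other entire functions, and our lower bound adapts their approach. In the other direction, counting dimensions gives a polynomial that is small on the curve, but it gives no control of the information that the polynomial carries. We obtain this control from H\"ormander's $L_2$ estimates, in the manner of Bombieri (1970). The weight that we construct for this purpose is the main technical step.

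Section~\ref{sec:id} describes the identified set. Section~\ref{sec:risk} introduces the regularized moment function and bounds the minimax risk. Section~\ref{sec:dist} establishes efficiency, and Section~\ref{sec:concl} concludes. Appendices~\ref{app:curve} and \ref{app:poly} develop the analytic tools, and Appendix~\ref{app:proofs} proves the main results.

\section{Identification}\label{sec:id}
Consider the model
\begin{equation*}
Y_{it}=\one\{\theta X_{it}+\alpha_i\ge\varepsilon_{it}\},\qquad i=1,\dots,n,\quad t=1,\dots,T,
\end{equation*}
where $T\ge2$ and $X_{it}\in\{0,1\}$. We study two specifications.

\begin{example}[State dependence]\label{ex:dyn}
The regressor is $X_{it}=Y_{i,t-1}$. We observe $Y_{i0}$ and condition on it, so its relation to $\alpha_i$ is unrestricted.
\end{example}

\begin{example}[Binary treatment]\label{ex:stat}
The sequence $(X_{it})_{t\le T}$ is nonrandom and takes each value at least $\kappa T$ times, for a fixed $\kappa>0$.
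\end{example}

The \emph{design} of unit $i$ is $Y_{i0}$ in the first example and $(X_{it})_{t\le T}$ in the second. Designs may differ across units, and all bounds below are uniform over them.

\begin{assumption}\label{as:main}
(i) The model is that of Example~\ref{ex:dyn} or \ref{ex:stat}; (ii) given the effects and designs, the $\varepsilon_{it}$ are i.i.d.\ $N(0,1)$; (iii) $\theta\in\Theta$, a compact interval of positive length that does not contain $0$.
\end{assumption}

Let $\Phi$ and $\phi$ be the standard normal distribution function and density, and put
\begin{equation*}
p=\Phi(\alpha),\qquad q=\Phi(\alpha+\theta).
\end{equation*}
The probability of every outcome sequence is a polynomial in $(p,q)$ of degree at most $T$. The data therefore reveal finitely many moments of a measure carried by the curve $\alpha\mapsto(p,q)$. For the logit link this curve is algebraic, and its equation is an exact moment condition. For the probit link it is not, and the question is how nearly a polynomial can vanish on it.

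Fix a design, a true coefficient $\theta_0\in\Theta$, and a true distribution $\pi_0$ of the effect. For $\mathcal A\subset\R$, let $I_0(\mathcal A)$ be the set of $\theta\in\Theta$ for which some distribution $\pi$ on $\mathcal A$ generates the same law of $(Y_{i1},\dots,Y_{iT})$ as $(\theta_0,\pi_0)$. Write $B(r)=\{\theta\in\Theta:|\theta-\theta_0|\le r\}$.

\begin{theorem}\label{thm:id}
Suppose that Assumption~\ref{as:main} holds, and let $A,b>0$. There are $c,C>0$, depending only on $(\Theta,\kappa,A,b)$, such that for all $T\ge2$:
\begin{enumerate}
\item[(i)] If $\pi_0([-A,A])\ge1/2$, then $I_0(\R)\subset B(Ce^{-cT^2})$. If $\pi_0$ has a density bounded below by $be^{-\alpha^2/b}$, then $I_0(\R)\supset B(e^{-CT^2})$.
\item[(ii)] If $\pi_0([-A,A])=1$, then $I_0([-A,A])\subset B(Ce^{-cT^2\log T})$. If in addition $\pi_0$ has a density bounded below by $b$ on $[-A,A]$, then $I_0([-A,A])\supset B(e^{-CT^2\log T})$.
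\end{enumerate}
\end{theorem}

The outer bound in (i) applies to every $\pi_0$ for a suitable $A$, including discrete distributions. The inner bound applies, for instance, to normal effects, and shows that point identification then fails for every $T$. When several designs occur in the population, the identified set is the intersection of the corresponding sets, so the bounds carry over.

\section{Nonasymptotic Risk Bounds}\label{sec:risk}
From now on, the $\alpha_i$ are arbitrary constants in a known interval $[-A,A]$. We fix a compact interval $\Theta'$ that contains $\Theta$ in its interior and does not contain $0$. We drop the index $i$ when a single unit is considered.

\subsection{A Regularized Moment Function}
The four counts of the pairs $(X_t,Y_t)$ form a sufficient statistic. Let $f_{\theta,\alpha}$ be its probability mass function. Let $T_j$ be the number of periods with $X_t=j$, and let $\hat p$ and $\hat q$ be the means of $Y_t$ over the periods with $X_t=0$ and $X_t=1$ (set to $1/2$ if there are none). Let $\hat a$ and $\hat b$ be $\Phi^{-1}(\hat p)$ and $\Phi^{-1}(\hat q)$, truncated to $[-\bar A,\bar A]$ with $\bar A=A+\max_{\Theta'}|\theta|+3$.

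The long-run share of periods with $X_t=1$ is $\tau_1=p/(p+1-q)$ in Example~\ref{ex:dyn} and $\tau_1=T_1/T$ in Example~\ref{ex:stat}. With $\tau_0=1-\tau_1$ and $\nu=\Phi(1-\Phi)/\phi^2$, the Fisher information per period for $\theta$, net of $\alpha$, is
\begin{equation*}
J(\theta,\alpha)=\left(\frac{\nu(\alpha)}{\tau_0}+\frac{\nu(\alpha+\theta)}{\tau_1}\right)^{-1}.
\end{equation*}
We start from the plug-in moment function
\begin{equation*}
\xi_\theta=J(\theta,\hat a)\,(\hat b-\hat a-\theta).
\end{equation*}
It agrees with the normalized efficient score to first order, but has the usual $O(1/T)$ bias.

Let $\bar f_\theta$ be the average of $f_{\theta',\alpha}$ over $|\theta'-\theta|\le2T^{-1/2}$ and $|\alpha|\le A+1$. Let $\mathcal E=L_2(\bar f_\theta)$ be the space of functions of the counts, and let $\mathcal H=L_2[-A-1,A+1]$. Define $K:\mathcal E\to\mathcal H$ by $(K\psi)(\alpha)=\E_{\theta,\alpha}\psi$. The regularized moment function is
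\begin{equation}\label{eq:tik}
\psi_\theta=\lambda(\lambda I+K^*K)^{-1}\xi_\theta
=\arg\min_{\psi\in\mathcal E}\left\{\|\psi-\xi_\theta\|^2+\lambda^{-1}\|K\psi\|^2\right\}.
\end{equation}
The space $\mathcal E$ has dimension at most $(T+1)^2$, and no estimate of the distribution of the effects is needed.

\begin{theorem}\label{thm:moment}
Suppose that Assumption~\ref{as:main} holds. There are $c,C>0$ such that, for all $T\ge C$, $\lambda\in[e^{-cT^2\log T},1]$, $\theta\in\Theta'$, $|\theta'-\theta|\le T^{-1/2}$, and $|\alpha|\le A$,
\begin{equation*}
|\E_{\theta,\alpha}\psi_\theta|\le C\lambda^{1/3}\qquad\text{and}\qquad \E_{\theta',\alpha}(\psi_\theta-\xi_\theta)^2\le CT^{-3/2}.
\end{equation*}
\end{theorem}

The variance of $\xi_\theta$ is of order $1/T$. Hence the bias can be reduced to $\exp(-cT^2\log T)$, with a smaller $c$, at no first-order cost in variance.

\subsection{Minimax Risk}
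Let $\mathcal R_{n,T}$ be the infimum of the $r>0$ for which some estimator satisfies $\Pr(|\hat\theta-\theta|>r)\le1/4$ for all $\theta\in\Theta$ and all $\alpha_1,\dots,\alpha_n\in[-A,A]$.

\begin{theorem}\label{thm:minimax}
Suppose that Assumption~\ref{as:main} holds. There are $c,C>0$ such that, for all $n\ge1$ and $T\ge2$,
\begin{equation*}
c\left(\frac1{\sqrt{nT}}+e^{-CT^2\log T}\right)\le\mathcal R_{n,T}\le C\left(\frac1{\sqrt{nT}}+e^{-cT^2\log T}\right).
\end{equation*}
\end{theorem}

The risk is thus driven by two terms:
\begin{itemize}
\item the sampling error $(nT)^{-1/2}$, which would be present even if the effects were known;
\item the width of the identified set, which does not depend on $n$.
\end{itemize}

\section{Asymptotic Distribution}\label{sec:dist}
Put $\sigma_n=(nT)^{-1/2}$ and $\lambda=(nT)^{-2}$. Let $\tilde\theta$ be the projection of $n^{-1}\sum_i(\hat b_i-\hat a_i)$ on $\Theta$. Let $\psi_{\theta,i}$ and $J_i$ denote $\psi_\theta$ and $J$ for unit $i$. We define $\hat\theta$ as a minimizer of $|Z_n(\theta)|$, where
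\begin{equation*}
Z_n(\theta)=\frac1n\sum_{i=1}^n\psi_{\theta,i},
\end{equation*}
over the integer multiples $\theta$ of $\sigma_nT^{-1/4}$ that satisfy $|\theta-\tilde\theta|\le T^{-1/2}/2$. Finally, put $\bar J=n^{-1}\sum_iJ_i(\theta_0,\alpha_i)$ and $\hat J=n^{-1}\sum_iJ_i(\tilde\theta,\hat a_i)$.

\begin{theorem}\label{thm:clt}
Suppose that Assumption~\ref{as:main} holds. There is $c_0>0$ such that, if $n\to\infty$ and $\log n\le c_0T^2\log T$, then
\begin{equation*}
\sqrt{nT\bar J}\,(\hat\theta-\theta_0)\xrightarrow{d}N(0,1)\qquad\text{and}\qquad\hat J/\bar J\xrightarrow{p}1
\end{equation*}
along every sequence of designs, coefficients $\theta_0\in\Theta$, and effects in $[-A,A]$.
\end{theorem}

The variance $(nT\bar J)^{-1}$ is, to first order, the Cram\'er--Rao bound for $\theta$ in the presence of $\alpha_1,\dots,\alpha_n$. The usual Wald interval is uniformly valid, although the model is not identified for any $T$. Theorems~\ref{thm:minimax} and \ref{thm:clt} together locate the threshold.

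\begin{corollary}
Suppose that Assumption~\ref{as:main} holds, and let $T_n^*=\sqrt{\log n/\log\log n}$. There are $0<c<C$ such that, as $n\to\infty$:
\begin{enumerate}
\item If $T\ge CT_n^*$, then $\hat\theta$ is asymptotically normal, correctly centered, and efficient.
\item If $2\le T\le cT_n^*$, then $n^{1/4}\mathcal R_{n,T}\to\infty$, so no estimator is uniformly root-$n$ consistent.
\end{enumerate}
\end{corollary}

\section{Conclusions}\label{sec:concl}
In the two basic probit panel models, the identified set shrinks at the rate $\exp(-cT^2)$, and at the rate $\exp(-cT^2\log T)$ when the effects are bounded. With bounded effects, a Tikhonov-regularized moment function is efficient as soon as the panel is long enough, up to a constant factor, for root-$n$ estimation to be possible at all.

The results have limits. The constants are not explicit, they do not match between the upper and lower bounds, and they depend on the distance from $\Theta$ to $0$. The estimation results require bounded effects. We have not treated additional covariates or studied numerical performance.

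\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Babii, A. and J.-P. Florens (2017). Is completeness necessary? Estimation in nonidentified linear models. arXiv:1709.03473.

Beyhum, J., G. Dhaene, C. Pakel, and M. Weidner (2026). Approximate operator inversion for average effects in nonlinear panel models. arXiv:2605.05037.

Bombieri, E. (1970). Algebraic values of meromorphic maps. \emph{Inventiones Mathematicae} 10.

Bonhomme, S. (2012). Functional differencing. \emph{Econometrica} 80.

Bonhomme, S., K. Jochmans, and M. Weidner (2026). A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models. arXiv:2412.10304.

Bonhomme, S. and M. Weidner (2022). Minimizing sensitivity to model misspecification. \emph{Quantitative Economics} 13.

Botosaru, I., I. Loh, and C. Muris (2024). An adversarial approach to identification. arXiv:2411.04239.

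Carro, J. (2007). Estimating dynamic panel data discrete choice models with fixed effects. \emph{Journal of Econometrics} 140.

Chamberlain, G. (2010). Binary response models for panel data: Identification and information. \emph{Econometrica} 78.

Chernozhukov, V., I. Fern\'andez-Val, J. Hahn, and W. Newey (2013). Average and quantile effects in nonseparable panel models. \emph{Econometrica} 81.

Coman, D. and E. Poletsky (2003). Bernstein--Walsh inequalities and the exponential curve in $\C^2$. \emph{Proceedings of the AMS} 131.

Coman, D. and E. Poletsky (2007). Transcendence measures and algebraic growth of entire functions. \emph{Inventiones Mathematicae} 170.

Dhaene, G. and K. Jochmans (2015). Split-panel jackknife estimation of fixed-effect models. \emph{Review of Economic Studies} 82.

Dhaene, G. and M. Weidner (2023). Approximate functional differencing. arXiv:2301.13736.

Fern\'andez-Val, I. (2009). Fixed effects estimation of structural parameters and marginal effects in panel probit models. \emph{Journal of Econometrics} 150.

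Hahn, J. and W. Newey (2004). Jackknife and analytical bias reduction for nonlinear panel models. \emph{Econometrica} 72.

Heckman, J. (1981). The incidental parameters problem and the problem of initial conditions in estimating a discrete time-discrete data stochastic process. In \emph{Structural Analysis of Discrete Data with Econometric Applications}. MIT Press.

Honor\'e, B. and E. Tamer (2006). Bounds on parameters in panel dynamic discrete choice models. \emph{Econometrica} 74.

H\"ormander, L. (1990). \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed. North-Holland.

Neyman, J. and E. Scott (1948). Consistent estimates based on partially consistent observations. \emph{Econometrica} 16.

Olver, F. (1974). \emph{Asymptotics and Special Functions}. Academic Press.

Whittle, P. (1955). Some distribution and moment formulae for the Markov chain. \emph{Journal of the Royal Statistical Society B} 17.
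\par}

\newpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{A.\arabic{section}}
\renewcommand{\theequation}{A.\arabic{equation}}
\begin{center}{\LARGE\textbf{APPENDIX}}\end{center}

Throughout, $\theta\in\Theta'$. The positive constants $c,C$ depend only on $(\Theta',\kappa,A,b)$ and may change from line to line.

\section{The Probit Curve}\label{app:curve}
We regard $\Phi$ as an entire function. Put $Q(z)=\Phi(z+\theta)$, and write $P_\theta(z)=P(\Phi(z),Q(z))$ for a polynomial $P$. Let $N$ be a sufficiently large integer, $R=\sqrt N$, and $\mathcal Z=\{R\le|z|\le2R\}$. The chordal distance is
\begin{equation*}
[u,v]=\frac{|u-v|}{\sqrt{(1+|u|^2)(1+|v|^2)}}\le1.
\end{equation*}

Let $\iota=\one\{\Re z\ge0\}$. The classical expansion of the error function (Olver, 1974) states that, uniformly for bounded $v$,
\begin{equation}\label{eq:asym}
\iota-\Phi(z+v)=\frac{\phi(z+v)}{z+v}\left(1+O(|z|^{-2})\right),\qquad|z|\to\infty.
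\end{equation}
Consequently,
\begin{equation}\label{eq:ratio}
\frac{\iota-Q(z)}{\iota-\Phi(z)}=e^{-\theta z-\theta^2/2}\left(1+O(|z|^{-1})\right).
\end{equation}
Also, $|\Phi(z)|\le e^{C(1+|z|^2)}$ and $|\phi(z)|\le C(1+|z|)(1+|\Phi(z)|)$. The derivative $\phi$ never vanishes. If $|z|\le4R$, then $\Phi$ is injective on the disc of radius $c/R$ around $z$, because $\Re(\phi(\cdot)/\phi(z))>0$ there.

We first show that the complex curve never returns to its real part.

\begin{lemma}\label{lem:node}
If $\alpha\in\R$, $z\in\C$, $\Phi(z)=\Phi(\alpha)$, and $\Phi(z+\theta)=\Phi(\alpha+\theta)$, then $z=\alpha$.
\end{lemma}

\begin{proof}
Put $S=1-\Phi$, $M=S/\phi$, and $h=1/M$. For $\zeta=x+iy$ with $x,y>0$,
\begin{equation*}
M(\zeta)=\int_0^\infty e^{-\zeta t-t^2/2}\dx t=\int\frac{\phi(s)}{\zeta-is}\dx s=\int\frac{\zeta\phi(s)}{\zeta^2+s^2}\dx s.
\end{equation*}
The first formula gives $\Im M<0$. The second gives $\Re M>0$ and $\Re h\ge x$, since $\{u:\Re(1/u)\ge x\}$ is convex. The third gives $\Im(\zeta M)>0$. Let $W=y|M|^2+\Im M$. From $M'=\zeta M-1$ we obtain $\partial_xW-2xW=-\Im(\zeta M)<0$. Thus $e^{-x^2}W$ decreases to zero in $x$, and $W>0$. In summary,
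\begin{equation}\label{eq:haz}
\Re h\ge x,\qquad0<\Im h<y.
\end{equation}
Since $(\log S)'=-h$, the modulus $|S|$ is strictly decreasing in $x$ and strictly increasing in $y$ on this quadrant.

The claim is clear for real $z$. Otherwise, by conjugating and by exchanging $z$ and $z+\theta$, we may assume that $\Im z>0$ and $\theta>0$. Since $\Phi$ is not real on the punctured imaginary axis, $\Re z\notin\{0,-\theta\}$.

If $-\theta<\Re z<0$, then $S(\alpha+\theta)=|S(z+\theta)|>S(\Re z+\theta)$ and $\Phi(\alpha)=|S(-\bar z)|>\Phi(\Re z)$. These give $\alpha<\Re z<\alpha$, which is impossible. The case $\Re z<-\theta$ reduces to $\Re z>0$ on replacing $(z,\alpha)$ by $(-\bar z-\theta,-\alpha-\theta)$.

So let $\Re z>0$. Since $\phi(z)M(z)>0$ and $\arg M\in(-\pi/2,0)$, we have $\Re z\,\Im z>3\pi/2$. If $\Re z\le1$, then $\Im z>4$, and
\begin{equation*}
|S(z)|\ge|S(1+4i)|\ge\phi(1)e^8\int\frac{\phi(s)\,\dx s}{1+(4-s)^2}\ge\frac{\phi(1)e^8}{18}>1
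\end{equation*}
by Jensen's inequality. This is impossible, so $\Re z>1$.

We claim that $\Re h(\zeta)>h(\beta)$ whenever $\Re\zeta>1$, $\Im\zeta>0$, $\beta\in\R$, and $|S(\zeta)|=S(\beta)$. For $\beta\le0$, this follows from $h(\beta)\le h(0)<1$ and \eqref{eq:haz}. For $\beta>0$, the monotonicity of $|S|$ shows that its level set is a graph over $y$ that joins $\beta$ to $\zeta$ in the quadrant. Along it, $\dx\zeta/\dx y=i\bar h/\Re h$. Since $h'=h(h-\zeta)$,
\begin{equation*}
\frac{\dx}{\dx y}\Re h=\frac{|h|^2(y-\Im h)}{\Re h}>0,
\end{equation*}
which proves the claim. Hence the function $t\mapsto\log|S(z+t)|-\log S(\alpha+t)$ has a strictly negative derivative at each of its zeros in $[0,\infty)$. It cannot vanish at both $0$ and $\theta$.
\end{proof}

Let $g$ be the Green function, with pole at infinity, of the complement of the interval $\Phi([-A-2,A+2])$. It is continuous and subharmonic, vanishes exactly on this interval, and satisfies $g(p)\le\log(1+|p|)+C$. Let $a$ be the holomorphic extension of $\Phi^{-1}$ to a neighborhood of $(0,1)$. Define
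\begin{equation*}
\gamma(p)=Q(a(p)),\qquad w=q-\gamma(p),\qquad\Omega_\delta=\{(p,q)\in\C^2:g(p)<\delta,\ |w|<\delta\}.
\end{equation*}

\begin{lemma}\label{lem:sheets}
There are constants $C_*$ and $\delta>0$ such that:
\begin{enumerate}
\item[(i)] For every $p\in\C$, the equation $\Phi(z)=p$ has at most $CN$ solutions with $|z|\le4R$.
\item[(ii)] If $|p|=2$, it has at least $cN$ solutions in $\mathcal Z$.
\item[(iii)] For every $(p,q)\in\C^2$, at most $C$ of its solutions in $\mathcal Z$ satisfy $[q,Q(z)]\le e^{-C_*N}$.
\item[(iv)] If $(p,q)\in\Omega_\delta$, every solution $z\ne a(p)$ satisfies $[q,Q(z)]\ge\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|\Phi(z_*)-p|\ge c(1+|p|)$ for some $z_*\in\{0,1\}$, and $|\Phi-p|\le e^{CN}(1+|p|)$ on the disc of radius $10R$ around $z_*$. Apply Jensen's formula.

(ii) In the first quadrant put $\zeta=z^2/2$. By \eqref{eq:asym}, $1-\Phi(z)=e^{-F(\zeta)}$ with $F$ holomorphic and $F(\zeta)=\zeta+O(\log R)$ for $z\in\mathcal Z$. For each integer $k$ with $N\le2\pi k\le3N/2$, Rouch\'e's theorem gives a solution of $F(\zeta)=-\log(1-p)+2\pi ik$ within $C\log R$ of $2\pi ik$. The corresponding points $z$ are distinct and lie in $\mathcal Z$.

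(iii) Let $z=x+iy$ and $z'=x'+iy'$ be two such solutions in the same quadrant. By \eqref{eq:asym}, $e^{-CN}\le|\iota-Q|\le e^{CN}$ on $\mathcal Z$. For $C_*$ large, it follows that $(\iota-Q(z'))/(\iota-Q(z))=1+O(1/R)$. Then \eqref{eq:ratio} gives
\begin{equation*}
z'-z\in(2\pi i/\theta)\mathbf Z+O(1/R).
\end{equation*}
In particular, $x^2-x'^2=O(1)$. Taking moduli in \eqref{eq:asym} and using $\Phi(z)=\Phi(z')$ gives $\Re z^2-\Re z'^2=O(1)$. Hence $y^2-y'^2=O(1)$, and $|y-y'|\le C$ because $y$ and $y'$ have the same sign. Thus $z'$ lies in one of at most $C$ discs of radius $C/R$ determined by $z$. Distinct solutions are at least $c/R$ apart, so there are at most $C$ of them.

(iv) Otherwise there are $\theta_k\to\theta$, $p_k\to\Phi(\alpha)$ with $\alpha$ real, and $z_k\ne a(p_k)$ such that $\Phi(z_k)=p_k$ and $\Phi(z_k+\theta_k)\to\Phi(\alpha+\theta)$. If $|z_k|\to\infty$, then \eqref{eq:asym} gives $\Re z_k^2=O(\log|z_k|)$, so $|\Re z_k|\to\infty$. The ratio in \eqref{eq:ratio} is then not bounded away from $0$ and $\infty$, a contradiction. So a subsequence of $z_k$ converges, and its limit is $\alpha$ by Lemma~\ref{lem:node}. This contradicts the injectivity of $\Phi$ near $\alpha$.
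\end{proof}

The next lemma limits how small a polynomial can be on the curve. We write $\|P\|$ for the largest modulus of a coefficient of $P$.

\begin{lemma}\label{lem:lower}
Let $T\ge2$ and $N=C_0T$, where $C_0$ is a sufficiently large integer. If $\deg P\le T$, $\|P\|=1$, and $A\le r\le R$, then
\begin{equation*}
\int_{-r}^r|P_\theta(\alpha)|\dx\alpha\ge\exp\left(-CT^2\log(5R/r)\right).
\end{equation*}
\end{lemma}

\begin{proof}
By Cauchy's inequality, there is $p_0$ with $|p_0|=2$ such that $P(p_0,\cdot)$ has a coefficient of modulus at least $1$. By Lemma~\ref{lem:sheets} (ii) and (iii), we can select greedily $T+1$ points $z_j\in\mathcal Z$ with $\Phi(z_j)=p_0$ whose values $Q(z_j)$ are at least $e^{-C_*N}$ apart. These values are bounded by $e^{CN}$. Lagrange interpolation of $P(p_0,\cdot)$ at them gives $|P_\theta(z_j)|\ge e^{-CT^2}$ for some $j$.

Let $g_r$ be the Green function of $\C\setminus[-r,r]$, so that $\log(|z|/r)\le g_r(z)\le\log(1+2|z|/r)$. Put $g_*=1+\log(5R/r)$. Then $g_r(z_j)\le g_*-1$. On $\{g_r\le g_*\}$ we have $|z|\le5eR$, and therefore $|P_\theta|\le e^{CT^2}$. Let $\epsilon=\min\{1,\max_{[-r,r]}|P_\theta|\}$. The maximum principle on $\{0<g_r<g_*\}$ gives
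\begin{equation*}
-CT^2\le\log|P_\theta(z_j)|\le g_*^{-1}\log\epsilon+CT^2.
\end{equation*}
Hence $\log\epsilon\ge-CT^2g_*$. Since $P_\theta$ is $CT^3$-Lipschitz on $\R$, the integral is at least $c\epsilon^2/T^3$.
\end{proof}

\section{Polynomials That Nearly Vanish on the Curve}\label{app:poly}
We fix $\delta$ as in Lemma~\ref{lem:sheets}. We take it small enough that $\gamma$ is holomorphic and bounded on $\{g\le2\delta\}$, and that $\Omega_{2\delta}$ has the following properties: $p$ and $q$ stay away from $0$ and $1$, $|p(1-p)|\le1$, and $|1-q|\le2$.

The weight below grows like the logarithm of a polynomial of degree $CN$, but has a logarithmic valley of depth about $N^2$ along the curve. The two scales are compatible because of Lemma~\ref{lem:sheets} (iii): about $N$ sheets lie over a point $p$, but only boundedly many come extremely close to a given $(p,q)$.

\begin{lemma}\label{lem:weight}
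There is a plurisubharmonic function $\Psi$ on $\C^2$ such that:
\begin{enumerate}
\item[(a)] $\Psi(p,q)\le CN\log(2+|p|+|q|)$;
\item[(b)] $\Psi\ge\log|w|-CN$ on $\Omega_\delta$;
\item[(c)] if $|z|\le R$ and $p=\Phi(z)$, then
\begin{equation*}
\Psi(p,q)\le\max\{\log|q-Q(z)|,\ N^2\log(|z|/R)\}+CN\log(2+|p|+|q|).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix smooth nonnegative functions $b_1,b_2$ on $(0,\infty)$. Let $b_1(r)=1-\log r$ for $r\le1$ and $b_1(r)=0$ for $r\ge2$. Let $b_2(r)=1$ for $r\le2$ and $b_2(r)=0$ for $r\ge3$. Put
\begin{equation*}
\ell=\ell_1+\ell_2,\qquad\ell_1(z)=N^2b_1(|z|/R),\qquad\ell_2(z)=C_*Nb_2(|z|/R).
\end{equation*}
Then $-\ell_1$ is subharmonic outside $\mathcal Z$, $|\Delta\ell_1|\le CN$ near $\mathcal Z$, and $|\Delta\ell_2|\le C$. Moreover, $\ell\ge C_*N$ on $\mathcal Z$. Define
\begin{equation*}
H(z,q)=\max\{\log[q,Q(z)],-\ell(z)\},\qquad\Psi_0(p,q)=\sum_{z:\,\Phi(z)=p}H(z,q).
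\end{equation*}
We have $H\le0$, and $H=0$ for $|z|\ge3R$, so the sum is finite. We now add terms that make it plurisubharmonic.

Fix $(p_0,q_0)$, and let $z_1(p),\dots,z_k(p)$ be the local inverses of $\Phi$ with $|z_j(p_0)|\le3R$. By compactness, no other preimage contributes for $p$ near $p_0$. By Lemma~\ref{lem:sheets} (i), $k\le C_1N$ for a constant $C_1$. Call $j$ \emph{critical} if $z_j(p_0)\in\mathcal Z$ and $[q_0,Q(z_j(p_0))]\le e^{-C_*N}$. By Lemma~\ref{lem:sheets} (iii), at most $C$ indices are critical.

With $\omega(u)=\frac12\log(1+|u|^2)$, we have
\begin{equation*}
H(z,q)+\omega(q)+\omega(Q(z))=\max\{\log|q-Q(z)|,\ -\ell(z)+\omega(q)+\omega(Q(z))\}.
\end{equation*}
It follows that, near $(p_0,q_0)$, the function
\begin{equation}\label{eq:local}
H(z_j,q)+\omega(q)+\Big\{\omega(Q(z_j))+C|z_j|^2+CN|z_j|^2\one_{j\text{ critical}}\Big\}
\end{equation}
is plurisubharmonic. Indeed, if $j$ is critical or $z_j(p_0)\notin\mathcal Z$, the quadratic terms make both entries of the maximum plurisubharmonic. For the remaining $j$, the first entry is strictly the larger one near $(p_0,q_0)$.

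For critical $j$ and $p$ near $p_0$, \eqref{eq:asym} gives $N/|\phi(z_j)|^2\le C/|p-\iota|^2$ and $e^{-CN}\le|p-\iota|\le e^{CN}$. Hence the sum over $j$ of the terms in braces in \eqref{eq:local} has Laplacian in $p$ at most
\begin{equation*}
\rho(p)=\sum_{\Phi(z)=p,\ |z|<4R}\frac{\Delta(\omega\circ Q)(z)+C}{|\phi(z)|^2}+C\sum_{\iota\in\{0,1\}}\frac{\one\{e^{-CN}\le|p-\iota|\le e^{CN}\}}{|p-\iota|^2}.
\end{equation*}
This function is bounded, has compact support, and does not depend on $(p_0,q_0)$. The first sum integrates to $\int_{|z|<4R}(\Delta(\omega\circ Q)+C)$. This is at most $CN$ by Jensen's formula, since $0\le\omega\circ Q\le CN$ for $|z|\le8R$. The second sum also integrates to at most $CN$. Put
\begin{equation*}
v(p)=\frac1{2\pi}\int_\C\rho(\zeta)\log\frac{|p-\zeta|}{1+|\zeta|}\,\dx\zeta,\qquad\Psi=\Psi_0+C_1N\omega(q)+v(p),
\end{equation*}
where $\dx\zeta$ denotes area measure. Since $\Delta v=\rho$, the function $\Psi$ is plurisubharmonic.

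We have $v(p)\le CN\log(1+|p|)$, which gives (a). Keeping only the term $H(z,q)$ of $\Psi_0$ gives (c).

For (b), note that $|\phi(z)|\ge c(1+|z|)$ when $g(\Phi(z))\le2\delta$, by \eqref{eq:asym}. Also, $\Delta(\omega\circ Q)=2|Q'|^2/(1+|Q|^2)^2\le C(1+|z|)^2$. So $\rho\le CN$ on $\{g\le2\delta\}$. Splitting the integral over this set and its complement gives $v\ge-CN$ on $\{g\le\delta\}$. Finally, Lemma~\ref{lem:sheets} (i) and (iv) give $\Psi_0\ge\log[q,\gamma(p)]+CN\log\delta$ on $\Omega_\delta$.
\end{proof}

We use the following result (H\"ormander, 1990, Theorem 4.4.2). Let $\Lambda$ be plurisubharmonic on $\C^2$, and let $F$ be a $\bar\partial$-closed $(0,1)$-form with $\int|F|^2e^{-\Lambda}<\infty$. Then there is $u$ with $\bar\partial u=F$ and
\begin{equation}\label{eq:horm}
\int|u|^2e^{-\Lambda}(1+|p|^2+|q|^2)^{-2}\le\int|F|^2e^{-\Lambda}.
\end{equation}

\begin{proposition}\label{prop:poly}
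Let $G$ be holomorphic on $\Omega_\delta$ and real at real points, with $|G|\le C|w|$. There is a real polynomial $P$, divisible by $p(1-q)$, with $\deg P\le CN$ and $\|P\|\le e^{CN}$, such that:
\begin{enumerate}
\item[(i)] $|P-G|\le Ce^{-N}$ on $\Omega_{\delta/16}$;
\item[(ii)] $|P_\theta(\alpha)|\le e^{-cN^2}$ for all $\alpha\in\R$, and $|P_\theta(\alpha)|\le e^{-cN^2\log N}$ for $|\alpha|\le A+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Pi=p^N(1-p)^N(1-q)$ and $G_1=G/\Pi$, so that $|G_1|\le e^{CN}|w|$ on $\Omega_\delta$. Let $\chi$ be a smooth cutoff with values in $[0,1]$ and compact support in $\Omega_\delta$, equal to $1$ on $\Omega_{\delta/2}$, with $|\bar\partial\chi|\le C$.

The sublevel sets of $g$ are ellipses. Truncating the Chebyshev series of $\gamma$ therefore gives a polynomial $\tilde\gamma$, with degree and coefficients at most $C$, such that $|\tilde\gamma-\gamma|\le\delta/16$ on $\{g\le\delta\}$. The function
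\begin{equation*}
V=\max\left\{0,\ g(p)-\delta/4,\ \log\left(4|q-\tilde\gamma(p)|/\delta\right)\right\}
\end{equation*}
is plurisubharmonic and at most $C\log(2+|p|+|q|)$. It vanishes on $\Omega_{\delta/8}$ and is at least $c$ on $\Omega_\delta\setminus\Omega_{\delta/2}$.

Let $\Lambda=3\Psi+C_2NV$ and $F=G_1\bar\partial\chi$, with $C_2$ to be chosen. By Lemma~\ref{lem:weight} (b), $|G_1|^2e^{-3\Psi}\le e^{CN}/|w|$, which is integrable on $\Omega_\delta$. Hence
\begin{equation*}
\int|\chi G_1|^2e^{-\Lambda}\le e^{CN},\qquad\int|F|^2e^{-\Lambda}\le e^{CN-cC_2N}.
\end{equation*}
Let $u$ be as in \eqref{eq:horm}. On $\Omega_{\delta/8}$ we have $\Lambda\le CN$. None of these constants depends on $C_2$, so we can fix $C_2$ such that $\int_{\Omega_{\delta/8}}|u|^2\le e^{-2N}$. Since $u$ is holomorphic there, the mean value inequality gives $|u|\le Ce^{-N}$ on $\Omega_{\delta/16}$.

The function $P_1=\chi G_1-u$ is entire, and
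\begin{equation}\label{eq:P1}
\int|P_1|^2e^{-\Lambda}(1+|p|^2+|q|^2)^{-2}\le e^{CN}.
\end{equation}
By Lemma~\ref{lem:weight} (a) and the mean value inequality, $|P_1|\le(2+|p|+|q|)^{CN}$. So $P_1$ is a polynomial with $\deg P_1\le CN$ and $\|P_1\|\le e^{CN}$. Put $P=\Pi P_1$. Then (i) holds, because $P-G=-\Pi u$ and $|\Pi|\le2$ on $\Omega_{\delta/16}$.

For (ii), first let $|\alpha|+1\le R/2$, and put $\epsilon=((|\alpha|+1)/R)^{N^2}$. The map $(z,\eta)\mapsto(\Phi(z),Q(z)+\eta)$ is injective on the polydisc $\{|z-\alpha|<c/R,\ |\eta|<\epsilon\}$. Its real Jacobian there is $|\phi(z)|^2\ge e^{-CN}$, and its image is bounded. On this image, Lemma~\ref{lem:weight} (c) gives $e^{\Lambda}\le\epsilon^3e^{CN}$. The mean value inequality in $(z,\eta)$ and \eqref{eq:P1} yield
\begin{equation*}
|P_1(\Phi(\alpha),Q(\alpha))|^2\le e^{CN}\epsilon^{-2}\epsilon^3=e^{CN}\epsilon.
\end{equation*}
Now $\epsilon\le2^{-N^2}$, and $\epsilon\le e^{-cN^2\log N}$ when $|\alpha|\le A+1$. If instead $|\alpha|+1>R/2$, then $p(1-p)\le e^{-cN}$, so $|P_\theta(\alpha)|\le e^{-cN^2+CN}$. This proves (ii). Taking the real parts of the coefficients of $P_1$ preserves all of these properties.
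\end{proof}

We apply the proposition to
\begin{equation*}
G(p,q)=J(\theta,a(p))\,(a(q)-a(p)-\theta).
\end{equation*}
For small $\delta$, this function is holomorphic and bounded on $\Omega_{2\delta}$, uniformly over $\theta$ and the design. It vanishes when $w=0$, so $|G|\le C|w|$ on $\Omega_\delta$.

\section{Proofs of Main Results}\label{app:proofs}
We begin with standard expansions. Let the data of one unit be generated by $(\theta',\alpha)$, and put $(p_0,p_1)=(\Phi(\alpha),\Phi(\alpha+\theta'))$. The sums
\begin{equation*}
D_j=\frac1T\sum_{t=1}^T\one\{X_t=j\}(Y_t-p_j),\qquad j=0,1,
\end{equation*}
come from orthogonal martingales. Azuma's inequality gives
\begin{equation}\label{eq:azuma}
\Pr(|D_j|>x)\le2e^{-Tx^2/2}\qquad\text{for every }\alpha\in\R.
\end{equation}
Moreover, $\hat p-p_0=D_0T/T_0$ and $\hat q-p_1=D_1T/T_1$ when $T_0,T_1>0$.

Now let $|\alpha|\le A+1$ and $|\theta'-\theta|\le2T^{-1/2}$. In Example~\ref{ex:dyn}, the identity $\sum_tY_t=T_1+O(1)$ gives
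\begin{equation*}
T_1/T-\tau_1=\frac{D_0+D_1+O(1/T)}{1-p_1+p_0}.
\end{equation*}
In Example~\ref{ex:stat}, the left side is zero. Let $\mathcal G=\{|D_0|+|D_1|\le c_1\}$ for a small constant $c_1$, so that $\Pr(\mathcal G^c)\le Ce^{-cT}$. Decreasing $\kappa$ if necessary, we have for large $T$ that on $\mathcal G$,
\begin{equation}\label{eq:good}
T_0,T_1\ge\kappa T,\qquad(\hat p,\hat q)\in\Omega_{\delta/32},\qquad\xi_\theta=G(\hat p,\hat q).
\end{equation}
Define
\begin{equation*}
d_{\theta',\alpha}=\frac{D_1}{\tau_1\phi(\alpha+\theta')}-\frac{D_0}{\tau_0\phi(\alpha)},\qquad s_{\theta',\alpha}=J(\theta',\alpha)\,d_{\theta',\alpha}.
\end{equation*}
A Taylor expansion on $\mathcal G$ and the bound $\E D_j^4\le C/T^2$ give
\begin{equation}\label{eq:expand}
\begin{aligned}
\hat b-\hat a&=\theta'+d_{\theta',\alpha}+O(1/T),\\
\xi_\theta&=s_{\theta',\alpha}+J(\theta',\alpha)(\theta'-\theta)+O(1/T),
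\end{aligned}
\end{equation}
where the remainders are measured in $L_2$. In particular,
\begin{equation}\label{eq:prelim}
\E(\tilde\theta-\theta_0)^2\le C(T^{-2}+\sigma_n^2).
\end{equation}

The next lemma turns polynomials into statistics.

\begin{lemma}\label{lem:unbiased}
Let $P$ be a real polynomial, divisible by $p(1-q)$, of degree $d\le\kappa T$. There is a function $\psi_P$ of the counts such that $\E\psi_P=P(p,q)$ for all success probabilities $(p,q)$, and $|\psi_P|\le C^d\|P\|$.

Suppose further that $T_0,T_1\ge\kappa T$ and that $|P|\le C$ on the polydisc of a fixed radius $r$ around $(\hat p,\hat q)$. If $d\le cT$, with $c$ small enough in terms of $r$, then $|\psi_P-P(\hat p,\hat q)|\le C/T$.
\end{lemma}

\begin{proof}
We write $P$ as a linear combination of probabilities of events. In Example~\ref{ex:stat}, $(1-p)^jq^k$ is the probability that the first $j$ untreated outcomes are $0$ and the first $k$ treated outcomes are $1$. In Example~\ref{ex:dyn} with $Y_0=0$, $p(1-p)^jq^k$ is the probability that the path starts with $j$ zeros followed by $k+1$ ones. For $Y_0=1$, we use $(1-q)q^k(1-p)^j$ symmetrically. In each case these polynomials span $P$, with coefficients whose moduli sum to at most $C^d\|P\|$. Let $\psi_P$ be the same combination of the conditional probabilities of these events given the counts. This proves the first claim.

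For the second, list the outcomes with $X_t=0$ and those with $X_t=1$ as two binary words. In Example~\ref{ex:dyn}, the word of the state other than $Y_T$ necessarily ends with an exit from that state, and we delete this last letter. Given the counts, all paths are equally likely. They correspond one-to-one to the pairs of words with the given lengths and numbers of ones (cf.\ Whittle, 1955). So the words are conditionally independent and uniformly permuted.

Let the words have lengths $M_0,M_1\ge\kappa T-1$ and means $(p',q')=(\hat p,\hat q)+O(1/T)$. Each event above prescribes the first few letters of the two words. Hence $\psi_P$ is the two-sample $U$-statistic associated with $P$, and
\begin{equation*}
\psi_P=\sum_{j,k\le d}c_{jk}\,e_j^{(0)}e_k^{(1)}.
\end{equation*}
Here $c_{jk}$ are the Taylor coefficients of $P$ at $(p',q')$. The factor $e_j^{(l)}$ is the average of all products of $j$ distinct letters of word $l$, each centered at the mean of that word. In particular, $e_0^{(l)}=1$ and $e_1^{(l)}=0$.

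If $x_1,\dots,x_M\in[-1,1]$ sum to zero, then $|\prod_t(1+\zeta x_t)|\le e^{M|\zeta|^2/2}$. Cauchy's inequality at $|\zeta|^2=j/M$ and the bound $\binom Mj\ge(M/j)^j$ give $|e_j^{(l)}|\le(ej/M_l)^{j/2}$. Also, $|c_{jk}|\le C(2/r)^{j+k}$. When $d/T$ is small enough,
\begin{equation*}
\sum_{2\le j\le d}\left(\frac{4ej}{r^2M_l}\right)^{j/2}\le\frac{C}{T}\sum_{j\ge2}j\,2^{-j}\le\frac CT.
\end{equation*}
Thus $\psi_P=P(p',q')+O(1/T)=P(\hat p,\hat q)+O(1/T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:id}]
\emph{Outer bounds.} By adjusting $C$, we may assume that $T$ is large. Let $(\theta,\pi)$ generate the same law as $(\theta_0,\pi_0)$.

We first show that $|\theta-\theta_0|\le\delta/32$. Consider the event on which $T_0,T_1\ge\kappa T$, the truncation of $\hat a$ and $\hat b$ is inactive, and $|\hat b-\hat a-\theta_0|\le\delta/64$. Under $(\theta_0,\pi_0)$, its probability is at least $1/2-o(1)$. If $|\theta-\theta_0|>\delta/32$, then under $(\theta,\alpha)$ the event implies $|D_0|+|D_1|\ge c$, whatever the value of $\alpha\in\R$. By \eqref{eq:azuma}, its probability is then at most $Ce^{-cT}$, a contradiction.

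Take $P$ from Proposition~\ref{prop:poly} at $\theta$, with $N=\lfloor cT\rfloor$ chosen so that $\deg P^2\le\kappa T$. Lemma~\ref{lem:unbiased}, applied to $P^2$, gives
\begin{equation*}
\int P_{\theta_0}^2\,\dx\pi_0=\int P_\theta^2\,\dx\pi.
\end{equation*}
At real points of $\Omega_{\delta/32}$ we have $\partial_qG\ge c$. Hence $\partial_qP\ge c/2$ there, by Proposition~\ref{prop:poly} (i) and Cauchy's inequality. It follows that
\begin{equation*}
c|\theta-\theta_0|\le|P_{\theta_0}(\alpha)|+|P_\theta(\alpha)|\qquad\text{for }|\alpha|\le A.
\end{equation*}
Squaring and integrating over $[-A,A]$ with respect to $\pi_0$ gives $|\theta-\theta_0|\le C\sup_{\mathcal A}|P_\theta|$, where $\mathcal A=\R$ in (i) and $\mathcal A=[-A,A]$ in (ii). Proposition~\ref{prop:poly} (ii) yields both outer bounds.

\emph{Inner bounds.} Apply Lemma~\ref{lem:lower} with $r=R$ in (i) and $r=A$ in (ii). The density of $\pi_0$ is at least $e^{-CT}$ on $[-r,r]$. Hence, for $\deg P\le T$,
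\begin{equation*}
\|P\|\le e^{CL_T}\|P_\theta\|_{L_1(\pi_0)},
\end{equation*}
where $L_T=T^2$ in (i) and $L_T=T^2\log T$ in (ii). In particular, $P_\theta$ determines $P$. The linear functional $P_\theta\mapsto\int(P_{\theta_0}-P_\theta)\dx\pi_0$ is bounded by $CT^3|\theta-\theta_0|\,\|P\|$. Its norm on this subspace of $L_1(\pi_0)$ is therefore at most $1$ when $|\theta-\theta_0|\le e^{-C'L_T}$, for $C'$ large.

By the Hahn--Banach theorem, there is a real function $h$ with $|h|\le1$ such that
\begin{equation*}
\int P_\theta\,(1+h)\,\dx\pi_0=\int P_{\theta_0}\,\dx\pi_0\qquad\text{whenever }\deg P\le T.
\end{equation*}
Taking $P=1$ shows that $\pi=(1+h)\pi_0$ is a probability measure. Taking for $P$ the probability of each outcome sequence shows that $(\theta,\pi)$ generates the same law as $(\theta_0,\pi_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Take $P$ from Proposition~\ref{prop:poly} with $N=\lfloor cT\rfloor$ and $c$ small. Let $|\theta'-\theta|\le2T^{-1/2}$ and $|\alpha|\le A+1$. On $\mathcal G$, \eqref{eq:good}, Proposition~\ref{prop:poly} (i), and Lemma~\ref{lem:unbiased} give $|\psi_P-\xi_\theta|\le C/T$. Outside $\mathcal G$, both statistics are bounded by $e^{CN}$. Since $N/T$ is small,
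\begin{equation*}
\E_{\theta',\alpha}(\psi_P-\xi_\theta)^2\le CT^{-2}+e^{CN}\Pr(\mathcal G^c)\le CT^{-2}.
\end{equation*}
Also, $K\psi_P=P_\theta$, which is at most $e^{-cT^2\log T}$ in modulus on $[-A-1,A+1]$. The criterion in \eqref{eq:tik} is thus at most $CT^{-2}$ at $\psi_P$ for the stated range of $\lambda$. As $\psi_\theta$ minimizes it,
\begin{equation}\label{eq:var}
\|\psi_\theta-\xi_\theta\|^2\le CT^{-2},\qquad\|K\psi_\theta\|^2\le C\lambda.
\end{equation}

It remains to pass from averages to pointwise bounds. The Hessian of $\log f_{\theta',\alpha}$ in $(\theta',\alpha)$ is bounded by $CT$. By Taylor's formula and Jensen's inequality, the average of $f$ over the square of half-side $T^{-1/2}$ centered at $(\theta',\alpha)$ is at least $cf_{\theta',\alpha}$. If $|\theta'-\theta|\le T^{-1/2}$ and $|\alpha|\le A+1/2$, this square fills a fraction at least $cT^{-1/2}$ of the rectangle that defines $\bar f_\theta$. Hence $f_{\theta',\alpha}\le C\sqrt T\,\bar f_\theta$, and \eqref{eq:var} gives the second claim on this range.

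Together with \eqref{eq:expand}, the second claim gives $\E_{\theta,\alpha}\psi_\theta^2\le C/T$ for $|\alpha|\le A+1/2$. The score for $\alpha$ has variance at most $CT$. By the Cauchy--Schwarz inequality, $K\psi_\theta$ is therefore bounded and $C$-Lipschitz on this interval. It follows that $|K\psi_\theta(\alpha)|^3\le C\|K\psi_\theta\|^2\le C\lambda$ for $|\alpha|\le A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
The condition on $(n,T)$ implies $T\to\infty$. For small $c_0$, it also places $\lambda$ in the range of Theorem~\ref{thm:moment}. Let $S_n$ be the average of $s_{\theta_0,\alpha_i}$ over the units. It is a sum of $nT$ martingale differences bounded by $C/(nT)$, and their conditional variances add up to $\sigma_n^2\bar J(1+o_P(1))$. Since $c\le\bar J\le C$, the martingale central limit theorem gives
\begin{equation*}
S_n/(\sigma_n\bar J^{1/2})\xrightarrow{d}N(0,1).
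\end{equation*}

For nonrandom $\theta$ with $|\theta-\theta_0|\le T^{-1/2}$, put
\begin{equation*}
r_n(\theta)=Z_n(\theta)-S_n-\bar J(\theta_0-\theta).
\end{equation*}
Theorem~\ref{thm:moment}, \eqref{eq:expand}, and independence across units give $\operatorname{Var}r_n(\theta)\le C\sigma_n^2T^{-1/2}$.

To bound the mean, let $\theta'$ lie between $\theta$ and $\theta_0$. The score for $\theta'$ is $TD_1\phi(\alpha+\theta')/(p_1(1-p_1))$. It has variance at most $CT$, and its covariance with $s_{\theta',\alpha}$ is $J(\theta',\alpha)+O(1/T)$. By Theorem~\ref{thm:moment} and \eqref{eq:expand}, $\psi_\theta-s_{\theta',\alpha}$ has standard deviation $O(T^{-3/4})$. Hence
\begin{equation*}
\frac{\partial}{\partial\theta'}\E_{\theta',\alpha}\psi_\theta=J(\theta_0,\alpha)+O(T^{-1/4}).
\end{equation*}
Integrating from $\theta$ to $\theta_0$ and using $\lambda^{1/3}=\sigma_n^{4/3}$, we obtain
\begin{equation*}
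|\E r_n(\theta)|\le C\sigma_n^{4/3}+CT^{-1/4}|\theta-\theta_0|.
\end{equation*}

Fix $\epsilon>0$. By Chebyshev's inequality, the probability that $|r_n(\theta)-\E r_n(\theta)|>\epsilon(\sigma_n+|\theta-\theta_0|)$ at some grid point within $T^{-1/2}$ of $\theta_0$ is at most
\begin{equation*}
\frac{C}{\epsilon^2T^{1/2}}\sum_{k\ge0}\frac1{(1+kT^{-1/4})^2}\le\frac C{\epsilon^2T^{1/4}}\to0.
\end{equation*}
Thus $r_n(\theta)=o_P(1)(\sigma_n+|\theta-\theta_0|)$ uniformly over these grid points.

By \eqref{eq:prelim}, $\tilde\theta-\theta_0=o_P(T^{-1/2})$. With probability tending to one, the search window therefore lies within $T^{-1/2}$ of $\theta_0$ and contains the grid point nearest to $\theta_0+S_n/\bar J$. At that point $Z_n=o_P(\sigma_n)$, so $Z_n(\hat\theta)=o_P(\sigma_n)$ as well. Consequently,
\begin{equation*}
|S_n-\bar J(\hat\theta-\theta_0)|=o_P(1)(\sigma_n+|\hat\theta-\theta_0|),
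\end{equation*}
and $\hat\theta-\theta_0=S_n/\bar J+o_P(\sigma_n)$. The claim about $\hat J$ follows because $J$ is Lipschitz and $\E|\hat a_i-\alpha_i|\le CT^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimax}]
\emph{Lower bound.} Take all $\alpha_i=0$ and two coefficients at distance $c\sigma_n$. For small $c$, the Kullback--Leibler divergence between the two laws is small, and their total variation distance is below $1/2$. This gives $\mathcal R_{n,T}\ge c\sigma_n/2$.

Next, let $\pi_0$ be uniform on $[-A,A]$. By Theorem~\ref{thm:id} (ii), there are $\theta_0,\theta\in\Theta$ at distance $e^{-CT^2\log T}$ such that, for each unit, some $\pi_i$ on $[-A,A]$ makes $(\theta,\pi_i)$ observationally equivalent to $(\theta_0,\pi_0)$. Drawing the effects independently from these distributions gives identical laws for the whole sample. Two disjoint events cannot both have probability at least $3/4$, so $\mathcal R_{n,T}\ge|\theta-\theta_0|/2$.

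\emph{Upper bound.} For bounded $T$, the claim is trivial because $\Theta$ is bounded. Theorem~\ref{thm:clt} holds along every sequence, so there is $n_0$ such that $\mathcal R_{n,T}\le C\sigma_n$ whenever $n\ge n_0$ and $\log n\le c_0T^2\log T$. For $n<n_0$, the same bound follows from \eqref{eq:prelim}. If $\log n>c_0T^2\log T$, we use only $\lfloor\exp(c_0T^2\log T)\rfloor$ of the units, which gives $\mathcal R_{n,T}\le C\exp(-c_0T^2\log T/2)$.
\end{proof}

\end{document}
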